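# Uniform Sobolev inequalities on compact manifolds beyond the Stein–Tomas range

Claude

*Autonomous unpublished manuscript*

**Abstract.** Shao and Yao proved uniform $L^p\to L^q$ resolvent estimates on compact manifolds for $1/p-1/q=2/n$ and $\min(q,p')\ge 2(n+1)/(n-1)$, and asked whether this range is sharp. We show that on every compact manifold the estimates hold in a strictly larger range. The gain is an explicit function of the volume expansion rate of the geodesic flow, and we construct metrics for which it is optimal. It follows that the Shao–Yao range is exactly the range common to all metrics. We also show that the Euclidean restriction conjecture implies the full Kenig–Ruiz–Sogge range on every compact manifold, outside a sufficiently wide parabola.

## 1. Introduction

Let $(M,g)$ be a smooth closed Riemannian manifold of dimension $n\ge3$. Call $(p,q)$ a *Sobolev pair* if $1<p<q<\infty$ and $1/p-1/q=2/n$, and put $r=\min(q,p')$. For $\mu_0>0$ consider the estimate

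$$\|f\|_{L^q(M)}\le C\|(\Delta_g+(\lambda+i\mu)^2)f\|_{L^p(M)},\qquad \lambda\ge1,\ |\mu|\ge\mu_0, \tag{1.1}$$

with $C$ independent of $\lambda,\mu,f$. By duality and interpolation, its validity depends on the pair only through $r$, and persists when $r$ increases. Put

$$q_0=\frac{2n}{n-1}\ <\ q_*=\frac{2(3n+1)}{3n-3}\ <\ q_c=\frac{2(n+1)}{n-1}.$$

### Known results

On $\mathbb R^n$ the sharp range is $r>q_0$, by Kenig, Ruiz and Sogge [KRS]. On compact manifolds, Dos Santos Ferreira, Kenig and Salo [DKS] proved (1.1) for $q=p'$; see also [BSSY]. The main theorem of Shao and Yao [SY] gives (1.1) for $r\ge q_c$ and $\mu_0=1$.

The full range $r>q_0$ is known on the round sphere [HS] and the flat torus [BHSS]. Other work treats dual exponents off the Sobolev line, singular potentials and rough metrics [FS, BDK, BHSS, C]. To our knowledge, $r\ge q_c$ has remained the best range on a general manifold.

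Shao and Yao asked whether their range is sharp, and Kwon and Lee [KL] record the question as open. Blair, Huang, Sire and Sogge [BHSS] asked whether the range $r>q_0$ holds on all manifolds.

### New results

Let $\Phi_t$ be the geodesic flow on $S^*M$, and let $s_i$ denote singular values. Define

$$J(t)=\sup_{\rho\in S^*M}\prod_i\max\{1,s_i(d_\rho\Phi_t)\},\qquad \Lambda=\lim_{t\to\infty}\frac{\log J(t)}t\in[0,\infty).$$

The limit exists by submultiplicativity. By Oseledets' theorem and [Sch], $\Lambda$ is the supremum, over ergodic invariant measures, of the sum of the positive Lyapunov exponents. For example, $\Lambda=0$ on Zoll manifolds. Set

$$\mu_*(r)=\frac\Lambda2\Big(\frac{q_c}r-1\Big).$$

**Theorem 1.** *On every $(M,g)$, estimate (1.1) holds if $q_*<r<q_c$ and $\mu_0>\mu_*(r)$.*

**Theorem 2.** *For every $n\ge3$ and every prescribed $\Lambda>0$ there is a smooth metric on $S^n$ with expansion rate $\Lambda$ such that*

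$$\sup_{\lambda\ge1}\|(\Delta_g+(\lambda+i\mu)^2)^{-1}\|_{L^p\to L^q}=\infty$$

*whenever $q_0<r<q_c$ and $0<|\mu|\le\mu_*(r)$.*

Taking $\mu_0=1$ answers both questions above.

**Corollary.** *On every $(M,g)$, the Shao–Yao estimate for $\lambda,|\mu|\ge1$ holds in the strictly larger range*

$$r>\max\Big\{q_*,\ \frac{\Lambda}{\Lambda+2}\,q_c\Big\}.$$

*For each $\Lambda\ge3n+1$ there is a metric for which this is exactly the range of validity. No Sobolev pair with $r<q_c$ is valid for all metrics.*

To go below $q_*$ we transfer estimates from Euclidean space. Write $E(s,q)$ for the statement

$$\Big\|\int_{S^{n-1}}e^{ix\cdot\omega}G(\omega)\,d\omega\Big\|_{L^q(|x|\le R)}\le C_\varepsilon R^\varepsilon\|G\|_{L^s(S^{n-1})}\qquad(R\ge1,\ \varepsilon>0).$$

**Theorem 3.** *There is a constant $C_n$, depending only on $n$, with the following property. Suppose that $E(q_1,q_1)$ holds for some $q_1$ with $q_0<q_1<\min\{q_c,\frac{2n^2}{(n-2)(n+1)}\}$. Then on every $(M,g)$, estimate (1.1) holds for $r>q_1$ and $\mu_0>C_n\Lambda$. In particular, the restriction conjecture for $S^{n-1}$ implies (1.1) in the full range $r>q_0$ whenever $\mu_0>C_n\Lambda$.*

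For $n=3$, the recent preprint [O] announces the $L^\infty\to L^q$ extension estimate for all $q>3$. By factorization [B] this gives $E(q,q)$ for all $q>3$. Granting that result, Theorem 3 gives the full Kenig–Ruiz–Sogge range on every compact three-manifold for $\mu_0>C_3\Lambda$. Independently of [O], Theorem 3 and [GWX, Corollary 1.2] give $r>2(3n+2)/(3n-2)$ for $3\le n\le8$.

We do not determine the optimal $\mu_0$ when $r\le q_*$, and for $n\ge4$ the full range remains conditional.

### Method

The estimate can fail because a wave leaving a point may be squeezed by the flow onto a single geodesic faster than $e^{-\mu t}$ damps it. For Theorem 1 we bound this squeezing in terms of $\Lambda$. We then apply the microlocal Kakeya–Nikodym estimate of Blair and Sogge [BS], in the form extended by Gao, Wu and Xi [GWX], and remove an $\varepsilon$-loss using Tao's sparse coverings [T].

For Theorem 3 we sort wave packets by their distance from conjugate points. This reduces matters to tubes so thin that the metric is effectively Euclidean.

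The metric in Theorem 2 imitates the umbilic points of an ellipsoid, whose return maps appear in the study of quasimodes in [STZ].

## 2. Preliminaries

Write $d=n-1$, $h=1/\lambda$, $P=\sqrt{-\Delta_g}$ and $U(t)=e^{-itP}$. Let $\phi(x,y)$ be the Riemannian distance. By duality and conjugation we assume $r=q$ and $\mu>0$. Then

$$(\Delta_g+(\lambda+i\mu)^2)^{-1}=\frac1{i(\lambda+i\mu)}\int_0^\infty e^{i\lambda t-\mu t}\cos(tP)\,dt. \tag{2.1}$$

### 2.1. Reduction to one time interval

By [SY, Theorem 2.1], inserting in (2.1) a cutoff $\chi(t)$ of small support, equal to $1$ near $0$, gives an operator that is uniformly bounded from $L^p$ to $L^q$ whenever $r>q_0$. It remains to treat the cutoff $1-\chi$.

Dilating the metric divides $\lambda$, $\mu$ and $\Lambda$ by the same factor. So in Sections 2–6 we assume that $\chi=1$ on $[0,3]$ and that the injectivity radius is at least $10$.

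Fix $0\le b\in C_c^\infty((\frac12,1))$ with $\int b=1$, and put

$$S_\lambda=\int b(t)e^{it(\lambda-P)}dt.$$

**Lemma 4.** *Estimate (1.1) holds if, for some $\gamma\in[0,\mu_0)$, all large $\lambda$ and all $T\ge1$,*

$$\|S_\lambda^2U(T)\|_{p\to q}\lesssim\lambda e^{\gamma T}. \tag{2.2}$$

*Proof.* When $\lambda$ is bounded above, $S_\lambda^2U(T)$ is smoothing, uniformly in $\lambda$ and $T$. Hence, for all real $\lambda$,

$$W_T(\lambda)=\int(b*b)(t-T)e^{it\lambda}\cos(tP)\,dt$$

has norm $O((1+|\lambda|)e^{\gamma T})$. By a partition of unity, for $t>0$,

$$(1-\chi(t))e^{-\mu t}=\sum_k(b*b)(t-T_k)\,m_k(t-T_k).$$

Here the $T_k\ge1$ form an arithmetic progression, and the $m_k$ are supported in a fixed compact interval where $b*b>0$. Also $\|m_k\|_{C^3}\lesssim e^{-\mu_0T_k}$ uniformly for $\mu\ge\mu_0$.

The $k$th term contributes $(2\pi)^{-1}\int\hat m_k(\tau)e^{-i\tau T_k}W_{T_k}(\lambda+\tau)\,d\tau$ to the integral in (2.1). This has norm $O((1+\lambda)e^{(\gamma-\mu_0)T_k})$. Sum over $k$ and divide by $|\lambda+i\mu|$. ∎

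From now on $\lambda$ is large and $\mathcal T=\lambda^{-d/2}S_\lambda$. By [So, §5.1], up to a smooth $O(h^\infty)$ remainder that we suppress, $\mathcal T$ has kernel

$$e^{i\lambda\phi(x,y)}a(x,y).$$

The amplitude is bounded in $C^\infty$ uniformly in $\lambda$, and is supported where $\frac12\le\phi\le1$. Sogge's spectral cluster estimates read

$$\|\mathcal T\|_{2\to q_c}+\|\mathcal T\|_{q_c'\to2}\lesssim h^{n/q_c}. \tag{2.3}$$

### 2.2. The wave packet transform

Choose finitely many volume-preserving charts and real cutoffs $\psi_j$ in them with $\sum\psi_j^2=1$. Fix a real $\varphi\in C_c^\infty(\mathbb R^n)$ with $\|\varphi\|_2=1$. In the $j$th chart put

$$\mathcal B_jv(x,\xi)=(2\pi h)^{-n/2}h^{-n/4}\int e^{-i\xi\cdot y/h}\varphi\Big(\frac{y-x}{\sqrt h}\Big)\psi_j(y)v(y)\,dy.$$

By Plancherel's theorem, $\mathcal B=(\mathcal B_j)_j$ is an isometry from $L^2(M)$ into vector-valued $L^2(T^*M)$, and

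$$\int|\mathcal Bv(x,\xi)|^2d\xi\lesssim\|v\|_\infty^2. \tag{2.4}$$

Give $T^*M$ the Sasaki metric and extend $\Phi_t$ homogeneously. Let $\mathcal K=\{\frac12\le|\xi|\le2\}$. Put $V_t=U(t)\beta(hP)$, where $\beta\in C_c^\infty((\frac12,2);[0,1])$ equals $1$ near $1$. Fix $\delta\in[\frac14,\frac12)$. We use two standard facts.

**(W)** Let $w=e^{i\lambda\psi}a_0$, with $\psi$ real and bounded in $C^\infty$, and $|\partial^\alpha a_0|\lesssim h^{-|\alpha|/2}$. Then $\mathcal Bw$ is $O(h^\infty)$ in $L^2$ outside the $h^\delta$-neighbourhood of $\{(y,d\psi(y)):y\in\operatorname{supp}a_0\}$. This follows by integration by parts.

**(P)** Fix $t_0$. For $0\le t\le t_0$ and a Borel set $E\subset T^*M$, let $E'$ be the $h^\delta$-neighbourhood of $\Phi_{-t}(E\cap\mathcal K)$. Then, uniformly in $E$ and $t$,

$$\|\mathcal BV_tv\|_{L^2(E)}\le\|\mathcal Bv\|_{L^2(E')}+O(h^\infty)\|v\|_2.$$

Indeed, $\mathcal BV_t\mathcal B^*$ is a contraction. Since $V_t$ is a Fourier integral operator, the kernel of this contraction decays rapidly at scale $\sqrt h$ away from the graph of $\Phi_t$ over $\{|\xi|\in\operatorname{supp}\beta\}$. See [CF] or [DyG, §3].

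### 2.3. The Kakeya–Nikodym estimate

**Theorem A** ([GWX, Theorems 1.2 and 1.3]). *Let $q_*\le q\le q_c$ and $\sigma=q_c/q-1$.*

*(a) For every $\varepsilon>0$ there is $\delta<\frac12$ such that*

$$\|\mathcal Tv\|_q\lesssim h^{n/q-\varepsilon}\|v\|_2^{1-\sigma}\Big(\sup_{h^\delta\le\theta\le1}\ \sup_\gamma\ \theta^{-d/2}\|v_{\gamma,\theta}\|_2\Big)^\sigma.$$

*Here $v_{\gamma,\theta}$ are the pieces of the wave packet decomposition of $v$ at scale $\theta$. Each is a smooth phase-space cutoff of $v$ to positions and directions within $O(\theta)$ of those of a unit geodesic segment $\gamma$.*

*(b) $E(s,q)$ holds for $1-2/s=\sigma$, that is, for $s'=\frac{n-1}{n+1}q$.*

## 3. Phase-space mass of a propagated point source

Define

$$m_\theta(v)=\sup_{\rho\in T^*M}\|\mathcal Bv\|_{L^2(B(\rho,\theta))},\qquad \mathcal N(v)=\sup_{h^\delta\le\theta\le1}\theta^{-n/2}m_\theta(v).$$

If $E$ is covered by $O(1/\theta)$ balls of radius $\theta\in[h^\delta,1]$, then

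$$\|\mathcal Bv\|_{L^2(E)}\lesssim\theta^{d/2}\mathcal N(v). \tag{3.1}$$

**Lemma 5.** *For each $\Lambda'>\Lambda$, uniformly in $T\ge0$ and large $\lambda$,*

$$\mathcal N(U(T)\mathcal Tf)\lesssim e^{\Lambda'T/2}\|f\|_1.$$

*Proof.* The unit neighbourhood of an ellipsoid with semiaxes $s_i$ is covered by $O(\prod\max\{1,s_i\})$ unit balls.

Fix $t_0$ and linearize $\Phi_{-t_0}$. For $h^\delta\le\theta\le\theta_0(t_0)$ and $E=B(\rho,\theta)$, the set $E'$ in (P) is then covered by $C_0J(t_0)$ balls of radius $\theta$. The constant $C_0$ is independent of $t_0$. To see this, note that $J(-t)=J(t)$, and that near $\mathcal K$ a fixed diffeomorphism conjugates $\Phi_t$ to $\Phi_t|_{S^*M}\times\mathrm{id}$.

Choose $t_0$ with $C_0J(t_0)\le e^{\Lambda't_0}$. Then (P) gives

$$m_\theta(V_{t_0}w)\le e^{\Lambda't_0/2}m_\theta(w)+O(h^\infty)\|w\|_2.$$

The same holds for $V_t$, $0\le t\le t_0$, with a fixed constant in place of $e^{\Lambda't_0/2}$. Write $T=kt_0+t$ and iterate, using $\|V_t\|_{2\to2}\le1$:

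$$m_\theta\big(U(T)\beta(hP)^{k+1}w\big)\lesssim e^{\Lambda'T/2}\big(m_\theta(w)+h^n\|w\|_2\big).$$

Take $w=\mathcal Tf$. Then $\|w\|_\infty\lesssim\|f\|_1$, so (2.4) gives $m_\theta(w)\lesssim\theta^{n/2}\|f\|_1$. Moreover $\|(1-\beta(hP)^{k+1})w\|_2=O(h^\infty)\|f\|_1$ uniformly in $k$, because $0\le1-\beta^{k+1}\le1$ and this function vanishes on a fixed neighbourhood of $1$.

This proves the bound for $\theta\le\theta_0$. For $\theta\ge\theta_0$, use $m_\theta(\cdot)\le\|\cdot\|_2$. ∎

## 4. Removing an ε-loss

**Lemma 6.** *Let $2<s\le q_1<q$ and assume $E(s,q_1)$. There is $\varepsilon>0$, independent of $\delta$, with the following property. If $A\ge1$ and*

$$\|v\|_2\le1,\qquad\mathcal N(v)\le A,\qquad\|\mathcal Tv\|_{q_1}\le h^{n/q_1-\varepsilon}A^{1-2/s}, \tag{4.1}$$

*then $\|\mathcal Tv\|_q\lesssim h^{n/q}A^{1-2/s}$.*

*Proof.* Put $u=\mathcal Tv$ and $\kappa=(q-q_1)/2$. We have $|u|+h|\nabla u|\lesssim1$. So it suffices to show, for $0<\eta\lesssim1$, that

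$$|\{|u|>\eta\}|\lesssim h^n\eta^{-q_1-\kappa}A^{(1-2/s)q_1}. \tag{4.2}$$

*Step 1: a sparse cover.* Let $X$ be a maximal $h$-separated subset of $\{|u|>\eta\}$. On a ball of radius $c\eta h$ about each point of $X$ we have $|u|>\eta/2$. Thus (2.3) gives $\#X\le N:=C\eta^{-q_c-n}$, where we take $C$ large.

Let $R_k=N^{C_1^k}$ for $0\le k\le K$, with $C_1=C_1(n)$ and $K$ chosen below. If $R_K>h^{-1/4}$, then $\eta\lesssim h^{c}$ with $c=c(n,K)>0$. In that case (4.2) follows from (4.1) and Chebyshev's inequality, provided $\varepsilon q_1\le c\kappa$. So assume $R_K\le h^{-1/4}$.

Assign $x\in X$ to $X_k$, where $k<K$ is the least index with

$$\#\big(X\cap B(x,hR_{k+1})\big)\le N^{(k+1)/K}.$$

Then $B(x,hR_k)$ contains at least $N^{k/K}$ points of $X$. Let $Y_k$ be a maximal $2hR_k$-separated subset of $X_k$. Each $x\in Y_k$ has at most $N^{1/K}$ points of $Y_k$ within distance $hR_{k+1}/2$. The balls $B(x,3hR_k)$, for $x\in Y_k$ and $k<K$, cover $\{|u|>\eta\}$.

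*Step 2: Euclidean approximation.* Fix $k$ and write $R=R_k$. For $x\in Y_k$ use polar coordinates $y=\exp_x(-t\omega)$, with $dy=j_x(t,\omega)\,dt\,d\omega$. Set

$$G_xv(\omega)=\int e^{i\lambda t}a(x,y)v(y)j_x(t,\omega)\,dt.$$

Let $\Pi$ be a smooth spectral cutoff at scale $R$ on $S^{n-1}$, equal to the identity on harmonics of degree at most $20R$. Its kernel satisfies $|\nabla^l\Pi(\omega,\omega')|\lesssim R^{d+l}(1+R|\omega-\omega'|)^{-2n}$.

Put $\Gamma_x=\Pi G_x$. Taylor expansion of $\phi$ and $a$, and the power series of $e^{iz\cdot\omega}$, give

$$u(\exp_x(hz))=\int e^{iz\cdot\omega}\,\Gamma_xv(\omega)\,d\omega+O(hR^2+e^{-R}),\qquad|z|\le3R. \tag{4.3}$$

The error is $O(R^{-2})$, hence less than $\eta/2$.

*Step 3: $\|\Gamma_xv\|_\infty\lesssim A$.* We have

$$\Gamma_xv(\omega')=\int e^{i\lambda\phi(x,y)}a(x,y)\Pi(\omega',\omega(y))v(y)\,dy.$$

Split the sphere smoothly into caps of radius $\theta=1/R\ge h^\delta$. For a cap at distance $l\theta$ from $\omega'$, the function paired with $v$ has $L^2$ norm $O(\theta^{-d/2}(1+l)^{-2n})$. By (W), its wave packet transform is negligible outside $O(1/\theta)$ balls of radius $\theta$. Apply (3.1) and sum over the caps.

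*Step 4: $\sum_{x\in Y_k}\|\Gamma_xv\|_2^2\lesssim N^{1/K}$.* Each $\Gamma_x$ has $L^2$ operator norm $O(1)$. The kernel of $\Gamma_x\Gamma_{x'}^*$ has the form

$$\int e^{i\lambda(\phi(x,y)-\phi(x',y))}a_1(y)\,dy,\qquad\|a_1\|_{C^l}\lesssim R^{2d+l}.$$

The phase difference divided by $\phi(x,x')$ is stationary only on the geodesic through $x$ and $x'$, and is uniformly nondegenerate in the transverse directions. Stationary phase gives the standard bound

$$\|\Gamma_x\Gamma_{x'}^*\|\lesssim R^{C}(\lambda\phi(x,x'))^{-d/2},\qquad C=C(n).$$

Consequently, if $C_1$ is large,

$$\sum_{x'\in Y_k}\|\Gamma_x\Gamma_{x'}^*\|\lesssim N^{1/K}+NR^CR_{k+1}^{-d/2}\lesssim N^{1/K}.$$

Schur's test proves the claim.

*Step 5: conclusion.* Since $2q_1/s\ge2$ and $\|\Gamma_xv\|_2\lesssim1$, Step 3 gives

$$\|\Gamma_xv\|_s^{q_1}\lesssim A^{(1-2/s)q_1}\|\Gamma_xv\|_2^2.$$

By (4.3), $E(s,q_1)$ and Step 4, for every $\varepsilon'>0$,

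$$|\{|u|>\eta\}|\lesssim h^n\eta^{-q_1}A^{(1-2/s)q_1}N^{1/K}R_K^{\varepsilon'}.$$

Choose $K$ large, and then $\varepsilon'$ small, so that $N^{1/K}R_K^{\varepsilon'}\lesssim\eta^{-\kappa}$. This gives (4.2). ∎

## 5. Proof of Theorem 1

Take $\Lambda'>\Lambda$ and $q_1\in(q_*,q)$. Define $s$ by $1-2/s=\sigma=q_c/q_1-1$. Then $2<s\le q_1$. Choose $\Lambda'$ close to $\Lambda$ and $q_1$ close to $q$, so that $\gamma:=\Lambda'\sigma/2<\mu_0$ and

$$\frac1{p'}<\frac2{sq_c}. \tag{5.1}$$

This is possible because the two sides of (5.1) equal $\frac{n-2}n-\frac1q$ and $\frac{n-1}{n+1}-\frac1{q_1}$.

Let $|f|\le1_F$, and put $M_0=\max\{1,\lambda^n|F|\}^{1/q_c}$. By (2.3) and the boundedness of the kernel, $\|\mathcal Tf\|_2\lesssim|F|/M_0$. For a small constant $c$, set

$$v=cM_0|F|^{-1}U(T)\mathcal Tf.$$

Then $\|v\|_2\le1$, and Lemma 5 gives $\mathcal N(v)\lesssim M_0e^{\Lambda'T/2}$.

By spectral localization, $\mathcal Bv$ is $O(h^\infty)$ outside the $h^\delta$-neighbourhood of $S^*M$. Inside that neighbourhood, the cutoff defining $v_{\gamma,\theta}$ is covered by $O(1/\theta)$ balls of radius $\theta$. So (3.1) bounds the supremum in Theorem A(a) by $O(M_0e^{\Lambda'T/2})$.

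With $\delta$ close enough to $\frac12$, Theorem A therefore supplies all the hypotheses of Lemma 6, with $A=CM_0e^{\Lambda'T/2}$. Undoing the normalization and using (5.1),

$$\|S_\lambda^2U(T)f\|_q\lesssim\lambda^{d-n/q}|F|M_0^{-2/s}e^{\gamma T}\le\lambda^{d-n/q-n/p'}|F|^{1/p}e^{\gamma T}=\lambda|F|^{1/p}e^{\gamma T}. \tag{5.2}$$

This holds, with the same $q_1$ and $\gamma$, for all Sobolev pairs near $(p,q)$. Since $p<q$, the Marcinkiewicz interpolation theorem gives (2.2). Lemma 4 finishes the proof. ∎

## 6. Proof of Theorem 3

**Proposition 7.** *Assume $E(q,q)$ with $q_0<q<q_c$. Fix $\Lambda'>\Lambda$ and $0<\varepsilon<\frac14$. For $T\ge1$ put $L=h^{-\varepsilon}e^{\Lambda'T}$. If $\|f\|_1\le1$ and $v=U(T)\mathcal Tf$, then*

$$\|\mathcal Tv\|_q^q\lesssim L^{C}h^n\|v\|_2^2+O(h^\infty),$$

*where the exponent $C$ depends only on $n$.*

This implies Theorem 3. Indeed, it suffices to treat $q$ slightly larger than $q_1$. Repeat Section 5 with $s=q_1$. Condition (5.1) holds because $q_1<2n^2/((n-2)(n+1))$. Lemma 5 and Proposition 7, the latter at the exponent $q_1$ and with $\varepsilon$ small, give (4.1) with $A$ a constant multiple of $M_0e^{C_n\Lambda'T}$. Hence (5.2) holds with $\gamma=C_n\Lambda'$, and we conclude as before.

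*Proof of Proposition 7.* Write $X\lessapprox Y$ for $X\lesssim L^CY$ with $C=C(n)$, and take $\delta=\frac12-\varepsilon$. Since $\|\mathcal Tv\|_\infty\lesssim\|v\|_2\lesssim1$, we may assume $L\le h^{-c}$ for a small $c=c(n)$. In particular $T\lesssim\log\lambda$.

By a partition of unity, assume that the amplitude of the outer operator $\mathcal T$ is supported very near a point $(x_0,y_0)$. Choose coordinates $(x',x_n)$ near $x_0$ such that the geodesic from $y_0$ through $x_0$ is transverse to the level sets of $x_n$. On the support, $x_n$ lies in a short interval $I_0$.

By (W), up to $O(h^\infty)$ only the part of $\mathcal Bv$ in a small neighbourhood $\mathcal O$ of $(y_0,-d_y\phi(x_0,y_0))$ contributes. Near $x_0$, the geodesics issuing from $\mathcal O$ are graphs over $I_0$.

*Step 1: wave packets.* Divide $\mathcal O$ into cubes $Q$ of side $\sqrt h$. Let $\gamma_Q$ be the geodesic issuing from the centre of $Q$. Write $Q\in\mathcal L_z$ if $Q$ lies within $CL\sqrt h$ of

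$$\{\Phi_t(\rho):\rho\in S_z^*M,\ T\le t\le T+1\}.$$

Put $v_z=U(T)\mathcal T\delta_z$. Apply (W), and then (P) repeatedly with a large step $t_0$ as in Lemma 5. Each step enlarges the radius of localization by a factor at most $e^{\Lambda't_0}$. So $\mathcal Bv_z$ is negligible on the cubes not in $\mathcal L_z$. Lemma 5 also gives $\|1_Q\mathcal Bv_z\|_2\lessapprox h^{n/4}$.

Set

$$c_Q=\int_{\{z:\,Q\in\mathcal L_z\}}f(z)\,1_Q\mathcal Bv_z\,dz,\qquad v_Q=\mathcal B^*c_Q,\qquad w_Q=\int_{\{z:\,Q\in\mathcal L_z\}}|f(z)|\,dz,$$

and discard the cubes with $w_Q=0$. Up to $O(h^\infty)$, we have $\mathcal Tv=\sum\mathcal Tv_Q$ and $\sum\|c_Q\|_2^2\le\|v\|_2^2$. Each $v_Q$ is supported in a ball of radius $O(\sqrt h)$, and

$$\|v_Q\|_\infty\lesssim h^{-n/4}\|c_Q\|_2\lessapprox w_Q.$$

*Step 2: conjugate points.* For $Q\in\mathcal L_z$, choose a geodesic $\gamma_{z,Q}$ from $z$ that witnesses this membership. Near $x_0$ it is within $O(L\sqrt h)$ of $\gamma_Q$ in position and direction. We claim that there is a set $\mathcal C_{z,Q}\subset\overline{I_0}$ of at most $d$ points with the following property: if $\exp_z\zeta$ is the point of $\gamma_{z,Q}$ at level $x_n=t$, then

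$$\|(d_\zeta\exp_z)^{-1}\|\lessapprox\operatorname{dist}(t,\mathcal C_{z,Q})^{-1}. \tag{6.1}$$

To prove this, use arclength $\tau$ and a parallel frame on the short segment over $I_0$. Normal Jacobi fields have the form

$$Y(\tau)=Z(\tau)\big(y_0+\Sigma(\tau)y_1\big),\qquad\Sigma(\tau)=\int_{\tau_0}^\tau(Z^{\mathsf T}Z)^{-1}.$$

Here $(y_0,y_1)=(Y,Y')(\tau_0)$, and $Z$ is the matrix solution with data $(\mathrm{Id},0)$, which stays close to the identity. The fields vanishing at $z$ form a Lagrangian subspace of data.

Suppose first that this subspace is a graph $y_0=-Hy_1$, with $H$ symmetric. Each of the $d$ ordered eigenvalues of $\Sigma(\tau)-H$ increases at rate at least $\frac12$. Mark, for each eigenvalue, the point where its modulus is least. Since $|y_0|\lesssim|Y(\tau)|+|y_1|$, we get

$$|Y(\tau)|\gtrsim\operatorname{dist}(\tau,\text{marked points})\,(|y_0|+|y_1|).$$

The constant is independent of $H$, so by taking limits the same holds for every Lagrangian subspace. Finally $|y_0|+|y_1|\gtrsim e^{-\Lambda'T}|Y'(0)|$. This proves (6.1).

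*Step 3: tubes.* Let $\mathcal W_{z,Q}$ be the partition of $I_0$ into the maximal dyadic intervals $I$ for which $\operatorname{dist}(I,\mathcal C_{z,Q})\ge|I|$ or $|I|\le\sqrt h$. It has $O(\log\lambda)$ members. Define

$$w_{Q,I}=\int_{\{z:\,Q\in\mathcal L_z,\ I\in\mathcal W_{z,Q}\}}|f(z)|\,dz,\qquad\pi_{Q,I}=w_{Q,I}/w_Q\in[0,1].$$

Then $\sum_{I\ni t}\pi_{Q,I}=1$ for every $t\in I_0$, and $\sum_I\pi_{Q,I}\lesssim\log\lambda$.

For an interval $I$ of length $\ell>\sqrt h/2$, put $\theta=\sqrt h/\ell$. Group the cubes $Q$ according to the position and slope of $\gamma_Q$ at the midpoint of $I$, using grids of mesh $\sqrt h$ and $\theta$ respectively. Call each group $\mathbf T$ a *tube over $I$*, and choose one of its geodesics as its axis $\gamma_{\mathbf T}$. Over $I$, all its geodesics stay within $O(\sqrt h)$ of the axis in position and within $O(\theta)$ in direction. Put

$$v_{\mathbf T}=\sum_{Q\in\mathbf T}\pi_{Q,I}v_Q,\qquad u_{\mathbf T}=\mathcal Tv_{\mathbf T},\qquad w_{\mathbf T}=\max_{Q\in\mathbf T}w_{Q,I},$$

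and discard the tubes with $w_{\mathbf T}=0$. Up to $O(h^\infty)$,

$$\mathcal Tv(x)=\sum_{I\ni x_n}\ \sum_{\mathbf T\text{ over }I}u_{\mathbf T}(x),\qquad\sum_I\sum_{\mathbf T\text{ over }I}\|v_{\mathbf T}\|_2^2\lessapprox\|v\|_2^2. \tag{6.2}$$

The function $v_{\mathbf T}$ is supported within $O(\theta)$ of $\gamma_{\mathbf T}$. The base point of $Q\in\mathbf T$ determines its direction up to $O(\sqrt h)$, and $|\xi|=1+O(L\sqrt h)$ on $Q$. Thus $\lessapprox1$ of the functions $v_Q$, $Q\in\mathbf T$, are nonzero at any point, and

$$\|v_{\mathbf T}\|_\infty\lessapprox w_{\mathbf T}. \tag{6.3}$$

*Step 4: counting tubes.* Cover the slab $x_n\in I$ by boundedly overlapping cubes $B$ of side $\sqrt h$ centred in it. For a tube over $I$, write $\mathbf T\sim B$ if $\gamma_{\mathbf T}$ passes within $CL\sqrt h$ of $B$. By (W), $u_{\mathbf T}$ is negligible on $B$ otherwise.

Let $\xi_{\mathbf T}$ be the unit covector of $\gamma_{\mathbf T}$ at the level of the centre of $B$. By the construction of the tubes,

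$$\text{each ball of radius }\lessapprox\theta\text{ contains }\xi_{\mathbf T}\text{ for only }\lessapprox1\text{ tubes }\mathbf T\sim B. \tag{6.4}$$

We claim that

$$\sum_{\mathbf T\sim B}w_{\mathbf T}\lessapprox1. \tag{6.5}$$

Since $\|f\|_1\le1$, it suffices to fix $z$ and show that only $\lessapprox1$ tubes $\mathbf T\sim B$ contain a cube $Q\in\mathcal L_z$ with $I\in\mathcal W_{z,Q}$. If $\ell\le\sqrt h$, this is (6.4). Otherwise, by (6.1), each such tube gives a vector $\zeta\in T_zM$ with $1\le|\zeta|\le T+3$ and

$$\operatorname{dist}(\exp_z\zeta,B)\lessapprox\sqrt h,\qquad\|(d_\zeta\exp_z)^{-1}\|\lessapprox\ell^{-1}. \tag{6.6}$$

We use polynomial approximation in the manner of Yomdin. The $k$th derivatives of $\exp_z$ on this region are $O_k(e^{k\Lambda'T})$; see [DyG, Appendix C]. Divide the region into $\lessapprox1$ cubes of side $1/L$. On each cube that meets the set (6.6), a Taylor polynomial $F$ of degree $O_\varepsilon(1)$ approximates $\exp_z$ to within $h$ in $C^1$.

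The set (6.6) is therefore contained in $\lessapprox1$ semialgebraic sets of complexity $O_\varepsilon(1)$, defined by the same inequalities for $F$ with larger constants. Each has $O_\varepsilon(1)$ components. Any two points of a component are joined within it by a semialgebraic arc of bounded complexity [YC, Chapter 4].

Along such an arc, each coordinate of $F$ has boundedly many intervals of monotonicity. The image of the arc thus has length $\lessapprox\sqrt h$. By the bound on $(dF)^{-1}$, the arc itself has length $\lessapprox\sqrt h/\ell=\theta$.

So (6.6) is covered by $\lessapprox1$ balls of radius $\theta$. The terminal direction of the geodesic is an $O(L)$-Lipschitz function of $\zeta$. Now (6.4) proves (6.5).

*Step 5: each tube is Euclidean.* Let $\mathbf T^*$ be the union of the cubes $2B$ with $\mathbf T\sim B$. We show that

$$\|u_{\mathbf T}\|_{L^q(\mathbf T^*)}\lessapprox h^{n/q}\|v_{\mathbf T}\|_q. \tag{6.7}$$

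Use Fermi coordinates $X=(X',X_n)$ along $\gamma_{\mathbf T}$, centred at its point $x_{\mathbf T}$ over the midpoint of $I$. Write $y=\exp_{x_{\mathbf T}}(-t\omega)$, with $\omega=(\omega',\sqrt{1-|\omega'|^2})$. For $x\in\mathbf T^*$ and $y\in\operatorname{supp}v_{\mathbf T}$,

$$|X'|\lesssim L\sqrt h,\qquad|X_n|\lesssim L\ell,\qquad|\omega'|\lesssim\theta. \tag{6.8}$$

The smooth function $\mathcal E=\phi(x,y)-t-X\cdot\omega$ vanishes to second order on $\{X=0\}$. By the first variation formula and Gauss' lemma, it also vanishes to second order on $\{X'=0,\ \omega'=0\}$. By Taylor's formula it is a sum of smooth multiples of

$$X_iX_j,\qquad X_iX_n\omega_j,\qquad X_n^2\omega_i\omega_j\qquad(i,j<n).$$

Since $\ell\theta=\sqrt h$, each of these is $O(L^2h)$ on the box (6.8).

After rescaling that box to unit size, the $k$th derivatives of $ae^{i\lambda\mathcal E}$ are $O(L^{Ck})$. So on the box this function has a Fourier expansion in $(X,\omega')$ whose coefficients have absolute sum $\lessapprox1$, uniformly in $t$. Each term gives the Euclidean extension operator evaluated at $\lambda X$, up to unimodular factors in $X$ and $\omega'$. Now $E(q,q)$ and Minkowski's inequality in $t$ give (6.7).

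*Step 6: summation.* Let $\psi_B$ be a bump function equal to $1$ on $B$ and supported in $2B$. For $\mathbf T\sim B$, up to a negligible error, $\psi_Bu_{\mathbf T}$ has Fourier support in a ball of radius $O(L\lambda\theta)$ about $\lambda\xi_{\mathbf T}$. By (6.4), the doubles of these balls have overlap $\lessapprox1$.

Insert smooth Fourier cutoffs to these balls, and interpolate between $L^2$ orthogonality and the triangle inequality in $L^\infty$. Followed by Hölder's inequality, this gives, up to $O(h^\infty)$,

$$\Big\|\sum_{\mathbf T\sim B}u_{\mathbf T}\Big\|_{L^q(B)}^q\lessapprox\Big(\sum_{\mathbf T\sim B}\|u_{\mathbf T}\|_{L^q(2B)}^{q'}\Big)^{q/q'}\le\Big(\sum_{\mathbf T\sim B}w_{\mathbf T}\Big)^{q-2}\sum_{\mathbf T\sim B}w_{\mathbf T}^{2-q}\|u_{\mathbf T}\|_{L^q(2B)}^q.$$

Sum over $B$ and $I$, noting that each $x_n$ lies in $O(\log\lambda)$ intervals. By (6.5), (6.7), (6.3) and (6.2), again up to $O(h^\infty)$,

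$$\|\mathcal Tv\|_q^q\lessapprox h^n\sum_{\mathbf T}w_{\mathbf T}^{2-q}\|v_{\mathbf T}\|_q^q\lessapprox h^n\sum_{\mathbf T}\|v_{\mathbf T}\|_2^2\lessapprox h^n\|v\|_2^2.\qquad∎$$

## 7. Proof of Theorem 2

In this section the letters $a,b,u,v,A,B,\ell$ have new meanings.

### 7.1. The metric

Choose $a\in C^\infty([0,1])$ with

$$a(u)=u\text{ near }0,\qquad a(1-u)=a(u),\qquad a'>0\text{ on }[0,\tfrac12),\qquad a''(\tfrac12)<0.$$

Put $b(v)=a(2v)/2$, $A=a(u)^2$ and $B=b(v)^2$. On $(0,1)\times(0,\frac12)\times S^{n-2}$, with coordinates $(u,v,\omega)$, let

$$g=(A+B)(du^2+dv^2)+AB\,g_{S^{n-2}}.$$

Collapse $S^{n-2}$ over the boundary of the rectangle. The result is a smooth closed Riemannian manifold $M$, as the following charts show.

- Near the open edge $u=0$, with $z=u\omega$, the metric is $B|dz|^2+(z\cdot dz)^2+(|z|^2+B)\,dv^2$.
- Near the corner $O=(0,0)$, it is the Euclidean metric in the coordinates $x=(uv\omega,(v^2-u^2)/2)$.

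The other edges and corners are treated in the same way.

Let $j$ be the length of the momentum in $S^{n-2}$. Then

$$(A+B)(|\xi|^2-1)=\Big(p_u^2+\frac{j^2}A-A\Big)+\Big(p_v^2+\frac{j^2}B-B\Big).$$

In the time $d\tau=dt/(A+B)$, the $u$ and $v$ motions on $S^*M$ therefore separate. The quantity $j$ is conserved, and the two brackets have constant values $c$ and $-c$.

### 7.2. The return map

Along a geodesic from $O$, the point $\omega$ is constant, $du/d\tau=a(u)$ and $dv/d\tau=b(v)$. All these geodesics reach the opposite corner $O'$ after the same length

$$\ell/2:=\int_0^1a+\int_0^{1/2}b.$$

The two directions along the edges are included by continuity.

Let $I(u)=\int_{1/2}^u a^{-1}$. Then $I(u)-I(2v)$ is constant along each of these geodesics. We have $I(u)=\log u+\text{const}$ near $0$, and $I(1-u)=-I(u)$. With $\bar u=1-u$ and $\bar v=\frac12-v$, it follows that the value of $\bar v/\bar u$ near $O'$ is one quarter of the value of $u/v$ near $O$.

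Label the rays from $O$ by $\zeta=(u/v)\omega$. This is a stereographic coordinate on $S^{n-1}$, with $\zeta=0$ at $e_n$, and the antipodal map is $\zeta\mapsto-\zeta/|\zeta|^2$. Label the rays from $O'$ by $(\bar u/\bar v)\omega$.

The geodesic with label $\zeta$ arrives at $O'$ along the ray $4\zeta/|\zeta|^2$ and leaves along the ray $-\zeta/4$. In particular $M$ consists of two balls glued by a Möbius map, so $M\cong S^n$. By symmetry, every geodesic from $O$ returns to $O$ at time $\ell$, and the return map on directions is

$$\Psi(\zeta)=\zeta/16.$$

### 7.3. The expansion rate

We show that

$$\Lambda=d\,\ell^{-1}\log16. \tag{7.1}$$

*Case $j\ne0$.* The orbit stays away from the edges. Each of the two potentials is a single well with a nondegenerate minimum, so $u(\tau)$ and $v(\tau)$ are periodic or sit at an elliptic equilibrium. Their variational equations have Floquet multipliers of modulus one, so the variations grow at most polynomially. The motion in $S^{n-2}$ and the time $t$ are recovered by integration. Hence all Lyapunov exponents vanish.

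*Case $j=0$, $c\ne0$.* The orbit avoids the corners, because $A+B\ge|c|$. It lies in a totally geodesic surface $\{\omega=\pm\omega_0\}$. Extending $a$ and $b$ to odd periodic functions, the previous argument applies to Jacobi fields tangent to this surface.

By rotational symmetry, each component normal to the surface satisfies the same scalar Jacobi equation. Rotations give the solution $y=a(u)b(v)$, and $|y|+|y'|$ is bounded above and below since $c\ne0$. By constancy of the Wronskian, all solutions grow at most linearly. Again all exponents vanish.

*Case $j=c=0$.* These are the geodesics through the corners. By §7.2 and the reflection $u\mapsto1-u$, they converge to the closed geodesic that runs around the edges, in one of its two orientations. Every invariant measure on this set is therefore carried by that closed geodesic.

Its linearized Poincaré map preserves the vertical Lagrangian subspace at $O$ and acts there as $16^{\pm1}$. Being symplectic, it has eigenvalues $16$ and $1/16$, each with multiplicity $d$. This proves (7.1).

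Dilating $g$ gives any prescribed $\Lambda>0$, and preserves (7.1), the map $\Psi$ and flatness near $O$.

### 7.4. Failure of the estimate

As before, take $r=q$ and $\mu>0$. Put $\alpha=\frac{n+1}q-\frac d2$ and $\theta_k=16^{-k}$. By (7.1), the hypothesis $\mu\le\mu_*(q)$ says that

$$e^{-\mu k\ell}\ge\theta_k^\alpha. \tag{7.2}$$

Suppose that the resolvent is bounded uniformly in $\lambda\ge1$ for this $\mu$. Then

$$G(\lambda)=\int_0^\infty e^{i\lambda t-\mu t}\cos(tP)\,dt$$

has $L^p\to L^q$ norm $O(1+|\lambda|)$ for all real $\lambda$. Here we use conjugation for $\lambda\le-1$ and elliptic regularity for $|\lambda|\le1$.

*Isolating the returns.* Fix $K\ge1$ and a bump function $\psi$ of small support with $\psi(0)=1$. Set

$$w_k=\Big(1-\frac{|k-K|}K\Big)_+,\qquad w(t)=\sum_{k=1}^{2K-1}w_k\psi(t-k\ell).$$

The function $|\hat w|$ is $|\hat\psi|$ times a Fejér kernel, so $\|\hat w\|_1\lesssim1$ uniformly in $K$. Hence the operator

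$$G_w(\lambda)=\int w(t)e^{i\lambda t-\mu t}\cos(tP)\,dt=\frac1{2\pi}\int\hat w(s)G(\lambda+s)\,ds$$

satisfies $\limsup_{\lambda\to\infty}\lambda^{-1}\|G_w(\lambda)\|_{p\to q}\le C$, with $C$ independent of $K$.

Apply it to $f_\lambda=\beta(P/\lambda)\delta_O$, for which $\|f_\lambda\|_p\lesssim\lambda^{n/p'}$. Since $1+n/p'+n/q=d$, in the flat coordinates at $O$ we get

$$\limsup_{\lambda\to\infty}\big\|\lambda^{-d}(G_w(\lambda)f_\lambda)(\cdot/\lambda)\big\|_{L^q}\le C. \tag{7.3}$$

*The limit.* The operator $U(\ell)$ is a Fourier integral operator associated with $\Phi_\ell$. Since $P$ has zero subprincipal symbol, $U(\ell)$ acts on principal symbols by transport of half-densities, up to a Maslov factor [DuG, §1]. The map $\Phi_\ell$ preserves the connected Lagrangian $T_O^*M\setminus0$, so on it this factor is a constant $e^{i\vartheta}$.

The metric is flat near $O$. Thus, for small $x$ and $t$, modulo smooth functions,

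$$U(k\ell+t)\delta_O(x)=(2\pi)^{-n}\int e^{i(x\cdot\xi-t|\xi|)}\sigma_k(\xi)\,d\xi.$$

Here $\sigma_k$ is a classical symbol of order $0$ with principal part $e^{ik\vartheta}\mathcal J_k(\xi/|\xi|)^{1/2}$, and $\mathcal J_k$ is the Jacobian of $\Psi^{-k}$ on $S^{n-1}$.

In $G_w(\lambda)f_\lambda$, the cutoff $\beta$ and the term $e^{itP}$ may be dropped with error $O(\lambda^{-\infty})$. Let $\lambda\to\infty$ through values with $e^{i(\lambda\ell+\vartheta)}=1$, and integrate in $t$ and $|\xi|$. The functions in (7.3) converge locally uniformly to a fixed nonzero multiple of

$$H_K(x)=\sum_kw_ke^{-\mu k\ell}\int_{S^{n-1}}e^{ix\cdot\eta}\mathcal J_k(\eta)^{1/2}\,d\eta.$$

By Fatou's lemma, $\|H_K\|_{L^q(\mathbb R^n)}\lesssim1$ uniformly in $K$.

*The contradiction.* We test against the Knapp functions

$$F_k(x)=\theta_k^{(n+1)/q'}e^{-ix_n}\exp\big(-\theta_k^2|x'|^2-\theta_k^4x_n^2\big).$$

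The integral $\int e^{ix\cdot\eta}F_k(x)\,dx$ is positive for every $\eta$. On the cap $|\eta-e_n|\le\theta_k$ it is $\gtrsim\theta_k^{-(n+1)/q}$, and there $\mathcal J_k\gtrsim\theta_k^{-d}$. Keeping only the $k$th term of $H_K$ and using (7.2),

$$\int H_KF_k\,dx\gtrsim w_k\,\theta_k^{\alpha-d/2+d-(n+1)/q}=w_k.$$

With $\varrho=1+|x'|+|x_n|^{1/2}$, summing a geometric series gives

$$\sum_{k=1}^{2K-1}|F_k|\lesssim\varrho^{-(n+1)/q'}(1+\theta_{2K}\varrho)^{-1}.$$

Since $|\{\varrho\le R\}|\lesssim R^{n+1}$, the right side has $L^{q'}$ norm $O(K^{1/q'})$. Hölder's inequality now yields

$$K=\sum_kw_k\lesssim\|H_K\|_q\,K^{1/q'}\lesssim K^{1/q'},$$

which is false for large $K$. ∎
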